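\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\Sp{\mathbb S}
\def\K{\mathcal K}\def\cA{\mathcal A}\def\cG{\mathcal G}\def\cP{\mathcal P}\def\cO{\mathcal O}
\def\PaB{\mathrm{PaB}}\def\Com{\mathrm{Com}}\def\GT{\mathrm{GT}}
\def\Sol{\mathrm{Sol}}\def\Aut{\mathrm{Aut}}\def\End{\mathrm{End}}
\def\Map{\mathrm{Map}}\def\Hom{\mathrm{Hom}}\def\Der{\mathrm{Der}}
\def\Tot{\mathrm{Tot}\,}\def\Bin{\mathrm{Bin}}\def\Ex{\mathrm{Ex}}
\def\Ad{\mathrm{Ad}}\def\eps{\varepsilon}

\title{On Spineless Cacti and All Solutions of Deligne's Conjecture\\ over the Integers and the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

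\begin{document}
\maketitle

\begin{abstract}
Kaufmann solved Deligne's conjecture over $\Z$ by means of the cellular chains of spineless cacti. We determine the space of all solutions, over every commutative ring and over the sphere spectrum. Over $\Z$ and over the sphere the answer is the same. It is a disjoint union of circles, indexed by the product of a pronilpotent Grothendieck--Teichm\"uller group with a copy of $\widehat\Z$ which is invisible rationally. We also show that the chain operad of cacti has exactly one lift to an operad of bounded below spectra.
\end{abstract}

\section*{Introduction}

Deligne's conjecture asks for an action of the chains of the little discs operad $D_2$ on Hochschild cochains which induces Gerstenhaber's product and bracket. It has many proofs, among them \cite{MS,KS,BF}. Kaufmann's proof \cite{K} works over $\Z$ and has two halves. The cellular chains $\K=CC_*(\mathcal Cact^1)$ of normalized spineless cacti form the operad of cup products and braces, and there is an equivalence $C_*(D_2)\simeq\K$.

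The second half involves a choice. As in \cite{DW}, a \emph{solution} over a commutative ring $R$ is a derived map of dg operads $C_*(D_2;R)\to\K\otimes R$ which sends the two generators of $H_*(D_2(2))$ to the cup product and the bracket. Each solution makes a cofibrant model of $C_*(D_2;R)$ act on the Hochschild complex of every $R$-algebra, and of every operad with a multiplication. The choice of $\K$ as target is harmless, since $\K$ is quasi-isomorphic to the operad of all natural operations on Hochschild cochains \cite{BBM}. Solutions form a space $\Sol(R)$, and the main theorem of \cite{K} provides a point of $\Sol(\Z)$. We compute the whole space, for every $R$.

Three groups occur in the answer.
\begin{itemize}
\item $\Bin(R)$ is the group of series $u\in1+(a-1)R[[a-1]]$ with $u(ab)=u(a)u(b)$.
\item $\Ex(R)$ is the group of symmetric multiplicative $2$-cocycles $c(a,b)\in R[[a-1,b-1]]$ modulo coboundaries.
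\item $\GT(R)$ is the group of solutions of Drinfeld's equations in the group-like elements of the completed $R$-group algebras of the pure braid groups. The subgroup which fixes the bracket is $\GT^1(R)$.
\end{itemize}

\noindent{\bf Theorem \ref{main}} {\it For every commutative ring $R$ the set $\pi_0\Sol(R)$ is a torsor under $\Ex(R)\rtimes\GT^1(R)$, and each component of $\Sol(R)$ is a $K(\Bin(R),1)$.}

\medskip
For $R=\Z$ the group-like elements form the pronilpotent completion, and we can compute $\Ex(\Z)$.

\medskip
\noindent{\bf Corollary \ref{integers}} {\it Kaufmann's solution identifies $\pi_0\Sol(\Z)$ with $\widehat\Z\times\GT^1(\Z)$, and each component has the homotopy type of a circle. The solutions which become homotopic to Kaufmann's over $\Q$ are exactly those in the factor $\widehat\Z$.}

\medskip
The solutions in $\widehat\Z$ are explicit. They keep the braiding and multiply the associator by values of a cocycle on Dehn twists.

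McClure and Smith \cite{MS} proved Deligne's conjecture for topological Hochschild cohomology as well, so one can define $\Sol(R)$ for a commutative ring spectrum $R$. One might expect the stable stems to contribute to $\Sol(\Sp)$. They do not.

\medskip
\noindent{\bf Theorem \ref{spectral}} {\it Let $R$ be a connective $E_\infty$-ring with $\Hom(\Q,\pi_kR)=\mathrm{Ext}(\Q,\pi_kR)=0$ for all $k>0$. Then $\Sol(R)\simeq\Sol(\pi_0R)$. In particular $\Sol(\Sp)\simeq\Sol(\Z)$.}

\medskip
So each solution over $\Z$ has a contractible space of lifts to ring spectra. The same method shows that Kaufmann's cell model determines the stable little discs operad.

\medskip
\noindent{\bf Theorem \ref{lift}} {\it Every operad of bounded below spectra whose integral chains are equivalent to $\K$ is equivalent to $\Sigma^\infty_+D_2$.}

\medskip
The closest earlier work is the following. The action of the Grothendieck--Teichm\"uller group on solutions in characteristic zero goes back to Kontsevich, Soibelman and Tamarkin \cite{Ko,KS,T2}. Willwacher \cite{W} proved that the homotopy derivations of the rational chain operad form the Lie algebra $\mathfrak{grt}$. This is the infinitesimal form of the case $R=\Q$ above. Fresse \cite{F2} computed the automorphisms of the rationalization of $D_2$. Horel computed those of $D_2$, of its profinite completion and of its $p$-completion \cite{H1,H2}. He also showed that the pro-$p$ group acts faithfully on the $p$-complete stable operad \cite{H2}, and he introduced an integral Grothendieck--Teichm\"uller group through binomial rings \cite{H3}, of which $\GT(R)$ is a version. The computations of Fresse and Horel concern maps which respect the diagonals of the spaces $D_2(n)$. A solution of Deligne's conjecture is not required to do so. We know of no earlier classification over $\Z$, over a general ring, or over $\Sp$.

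Several ideas are borrowed. Modelling chains by the bar construction of completed braid algebras is due to Tamarkin \cite{T1}, and twisting associators is due to Drinfeld \cite{Dr}. That products of deformation classes have too high a degree to affect automorphisms can be seen, rationally, in \cite[Theorem 1.3]{W}. The factor $\widehat\Z$ is akin to the extra maps between integral cochain algebras found by Mandell and To\"en \cite{Ma,To}.

\subsection*{Organization of the paper}

Section 1 computes derivations of $\K$ with coefficients in a $\Gamma$-module and derives two vanishing results. Section 2 uses the first of them to describe all endomorphisms of the chain operad by linear combinations of braids. Section 3 separates such an endomorphism into a cocycle and a group-like part, which gives the classification over rings. Section 4 uses the second vanishing result to pass to ring spectra. Section 5 says what is left open. The Appendix computes $\Ex(\Z)$.

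\section*{Notation}

Operads are symmetric, have one colour, and have nothing in arity zero unless we say otherwise. Bimodule means infinitesimal bimodule. Complexes are graded homologically, $[1]$ raises degrees, and $\Tot$ is the product totalization. We write $N$ for the nerve and $\Map$ for derived mapping spaces.

We use the standard rectification results \cite{PS}. Operads in simplicial $R$-modules, in connective complexes and in connective $HR$-modules have the same homotopy theory. Strict algebras over a cofibrant dg operad model the corresponding $\infty$-category of algebras. Linearization $X\mapsto R[X]$ is left adjoint to the forgetful functor from $R$-linear operads to operads in spaces.

For a commutative ring or connective $E_\infty$-ring $R$, let $\End(R)$ be the space of endomorphisms of $R[D_2]$ over the commutative operad $\Com_R$. Let $\Aut(R)$ be the union of its invertible components. For an ordinary ring $\Map(R[D_2],\Com_R)$ is discrete, so lying over $\Com_R$ just means inducing the identity on $H_0$.

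\section{Derivations of the chain operad of cacti}

\subsection{Derivations and $\Gamma$-modules}

Each $\K(n)$ is a bounded complex of finitely generated free $\Z[\Sigma_n]$-modules, and $\K(1)=\Z$. The operadic bar construction $Q$ of $\K$ has the same properties, and its cobar construction $E\to\K$ is a cofibrant resolution \cite{F1}. For an $E$-bimodule $V$ let
\[
\Der(V)=\prod_{n\ge2}\Hom_{\Sigma_n}(Q(n)[-1],V(n))
\]
be the complex of derivations $E\to V$. The functor $\Der$ is exact and preserves quasi-isomorphisms and homotopy limits. If $E\to\cO$ is a map and $V$ is an $\cO$-bimodule, the fibre of $\Map(E,\cO\oplus V)\to\Map(E,\cO)$ has homotopy groups $H_s\Der(V)$, $s\ge0$.

A \emph{$\Gamma$-module} is a contravariant functor $M$ from finite pointed sets to abelian groups. Its value on $\{0,\dots,n\}$, with base point $0$, is written $M(n)$. It is the same as a bimodule over the commutative operad with a unit in arity zero \cite{AT}. The two actions are $q^*:M(m)\to M(m+n-1)$ and $r^*:M(n)\to M(m+n-1)$. Here $q$ collapses the block $\{i,\dots,i+n-1\}$ to $i$, and $r$ collapses its complement to $0$. In particular $M$ is an $E$-bimodule.

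The formula $x\circ_iy=q^*x+r^*y$ makes $M$ an abelian group object in operads of sets. A simplicial $\Gamma$-module, such as $K(M,i)$, is therefore an operad in spaces. Since $K(M,i)$ is the fibre of $\Com\oplus M[i]\to\Com$ over $1$,
\begin{equation}\label{pis}
\pi_s\Map(D_2,K(M,i))=H_{s-i}\Der(M).
\end{equation}

\subsection{Comparison with the $2$-sphere}

Let $S^2=\Delta^2/\partial\Delta^2$. Evaluating a $\Gamma$-module on it gives a cosimplicial group $M(S^2)$, as in \cite{Pi}. Put $\bar M=\ker(M\to M(0))$. The next statement is the $\Gamma$-module form of the known comparison between $E_2$-cohomology and higher Hochschild cohomology \cite{Fra,FZ}.

\begin{prop}\label{sphere}
For a complex $M$ of $\Gamma$-modules there is a fibre sequence
\[
\Tot\bar M(S^2)[2]\to M(1)\to\Der(M).
\]
In particular $\Der(M)\simeq\Tot M(S^2)[3]$ if $M(1)=0$, and $\Der(M)\simeq M(1)$ if $M$ is constant.
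\end{prop}

\begin{proof}
Work in complexes of presheaves on finite sets, with the Day convolution for disjoint union. The presheaf $T$ represented by a point is a commutative algebra, and $T^{\otimes n}$ is represented by an $n$-element set. The free modules $T\otimes T^{\otimes n}$ are small projective generators of the $T$-modules. The maps from $T\otimes T^{\otimes m}$ to $T\otimes T^{\otimes n}$ have the pointed maps $\{0,\dots,m\}\to\{0,\dots,n\}$ as a basis. So $T$-modules are $\Gamma$-modules, with $\Hom_T(T\otimes T^{\otimes n},M)=M(n)$.

Regard $T$ as an $E$-algebra, forgetting its unit. We compute its derived derivations into $M$ in two ways.

First use the canonical quasi-free resolution $E(Q(T))\to T$ of \cite{F1}. It is a quasi-isomorphism here because its value on a set $S$ is the multilinear part of the same resolution of $\Z[x_s:s\in S]$. The resulting complex is $\prod_{n\ge1}\Hom_{\Sigma_n}(Q(n),M(n))$ with the convolution differential. Separating the factor $n=1$ shows that it is the fibre of a map $M(1)\to\Der(M)$.

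Second, these derivations are the unital $E_2$-derivations of the algebra $T_+\cong\mathbf 1\times T$ obtained by adjoining a unit. For an $E_2$-algebra $A$ in a stable presentably symmetric monoidal $\infty$-category, the cotangent complex lies in a cofibre sequence
\[
\textstyle\int_{S^1}A\to A\to L_A[2]
\]
of modules over the enveloping algebra $\int_{S^1}A$; see \cite{Fra} and \cite[7.3.5.1]{HA}. For commutative $A$, the algebra $\int_XA$ is the tensor of $A$ with the space $X$ \cite[5.5.3.8]{HA}. Take $A=T_+$ and extend scalars along $\int_{S^1}A\to A\to T$. The middle term becomes $T\otimes_A\int_{S^2}A$. This equals $\int_{S^2}T$, because $T$ is a factor of $A$ and $S^2$ is connected. So the derivations are corepresented by the $T$-module $\mathrm{cofib}(T\to\int_{S^2}T)[-2]$. Now $\int_{S^2}T$ is the realization of $[s]\mapsto T^{\otimes S^2_s}$, and applying $\Hom_T(-,M)$ to this simplicial module gives $M(S^2)$. The sequence follows.

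Finally, if $M(1)=0$ then its retract $M(0)$ vanishes, so $\bar M=M$. If $M$ is constant then $\bar M=0$.
\end{proof}

\subsection{Two vanishing results}

The simplicial set $S^2$ has at most one simplex besides the base point in each dimension $\le2$. Hence
\begin{equation}\label{three}
M(1)=0\quad\Longrightarrow\quad M(S^2)\text{ vanishes in cosimplicial degrees}\le2.
\end{equation}

\begin{cor}\label{tensor}
Let $M_1,\dots,M_j$, with $j\ge2$, be $\Gamma$-modules over a ring $R$ which vanish in arity one. Let $M=M_1\otimes_R\dots\otimes_RM_j$. Then $\Map(D_2,K(M,i))$ is contractible for $i\le j$.
\end{cor}

\begin{proof}
By \eqref{pis} and Proposition \ref{sphere}, its $\pi_s$ is $H^{i+3-s}(M(S^2))$. By \eqref{three} and the Eilenberg--Zilber theorem, $M(S^2)$ has no cohomology below degree $3j$. Since $j\ge2$, we have $i+3\le j+3<3j$.
\end{proof}

We shall use Dwyer's theorem \cite{Dw} twice. It says that the mod $p$ Eilenberg--Moore spectral sequence of a fibration over a connected base converges strongly if $\pi_1$ of the base acts nilpotently on the mod $p$ homology of the fibre.

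\begin{lem}\label{modp}
Let $M$ be a $\Gamma$-module of finite $\F_p$-vector spaces with $M(1)=0$. Let $V$ be a non-negatively graded complex of $\Gamma$-modules of finite $\F_p$-vector spaces. Then $\Der(V\otimes\tilde C_*(K(M,2);\F_p))$ is acyclic.
\end{lem}

\begin{proof}
By Proposition \ref{sphere} we must show that the totalization of the coefficients on $S^2$ is acyclic. All groups involved are finite, so this totalization is the dual of the realization of the degreewise dual. Realization commutes with tensor products. It therefore suffices to show that the realization of $[s]\mapsto C^*(K(M(S^2_s),2);\F_p)$ is $\F_p$.

Consider the functor $\Phi(W)=C^*(K(W^\vee,2);\F_p)$ from finite vector spaces to $E_\infty$-algebras over $\F_p$. It preserves finite coproducts by the K\"unneth theorem. So it extends by realization to a functor on simplicial vector spaces which preserves all homotopy colimits \cite[5.5.8.15]{HTT}. In particular $\Phi(W[1])\simeq\F_p\otimes^L_{\Phi(W)}\F_p$. Dwyer's theorem for the path fibrations over $K(\Z/p,2)$ and $K(\Z/p,1)$ gives
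\[
\Phi(\F_p[1])\simeq C^*(K(\Z/p,1);\F_p),\qquad\Phi(\F_p[2])\simeq\F_p^{\times p}.
\]
Hence $\Phi(\F_p[3])\simeq\F_p$, and so $\Phi(W)\simeq\F_p$ for every $2$-connected $W$. By \eqref{three} this applies to $W=M(S^2)^\vee$.
\end{proof}

\section{Linear combinations of braids}

In this section and the next, $R$ is an ordinary commutative ring.

\subsection{Parenthesized braids}

We recall the operad in groupoids $\PaB$; see \cite{F2,H1}. Its objects form the free operad on one binary generator $\mu$, so they are labelled planar binary trees. Its morphisms are the braids joining equal labels, and operadic composition is cabling. The automorphism groups in arity $n$ are pure braid groups $P_n$. The nerve $\cP=N\PaB$ is equivalent to $D_2$. Deleting strands extends $\PaB$ to an operad with a unit in arity zero.

Since the operad of objects is free, every operad in groupoids $\cG$ satisfies
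\begin{equation}\label{groupoid}
\Map(\cP,N\cG)\simeq N\Hom(\PaB,\cG).
\end{equation}
The groupoid on the right consists of operad maps and operadic natural isomorphisms. An isomorphism out of a given map is determined by its component at $\mu$, and this component can be chosen freely.

Let $\mathfrak t_n$ be the Drinfeld--Kohno Lie ring, with generators $t_{ij}=t_{ji}$ of weight one. It is an iterated semidirect product of free Lie rings on $1,\dots,n-1$ generators. The graded ring of $\Z[P_n]$ for the powers of the augmentation ideal is $U(\mathfrak t_n)$ \cite{FR,Pa}. For any field $k$, the algebra $H^*(P_n;k)$ is generated in degree one and has dimension $n!$ \cite{Ar}.

Put $U(n)=U(\mathfrak t_n)\otimes R$, with weight components $U_w(n)$ and augmentation ideal $\bar U(n)$. These are $\Gamma$-modules: a pointed map $f$ acts by the algebra map sending $t_{ij}$ to the sum of all $t_{ab}$ with $f(a)=i$ and $f(b)=j$. We have $\bar U(1)=0$.

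\subsection{The weight filtration}

Let $\cA$ be the $R$-linearization of $\PaB$. It has an augmentation $\eps$, and it is filtered by the powers of $I=\ker\eps$. Write $\hat\cA$ for the completion. Pure braids act trivially on $\mathrm{gr}\,\cA$, so $\mathrm{gr}\,\cA(x,y)=U(n)$ canonically for all objects $x,y$ of arity $n$. Cabling induces $u\otimes u'\mapsto q^*u\cdot r^*u'$, as one checks on generators.

The simplicial module $Y=R[\cP]$ is given by
\[
Y_s=\bigoplus_{x_0,\dots,x_s}\cA(x_0,x_1)\otimes\dots\otimes\cA(x_{s-1},x_s).
\]
Let $F^wY$ be the tensor product filtration. It is simplicial and satisfies $F^v\circ_iF^w\subset F^{v+w}$. Let $X^0$ be the nerve of the contractible groupoids on the objects of $\PaB$. Let $B_w$ be the simplicial $\Gamma$-module $[s]\mapsto(U^{\otimes s})_w$, the weight $w$ part of the bar construction of $U$. Then
\begin{equation}\label{gr}
\mathrm{gr}^wY=R[X^0]\otimes B_w.
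\end{equation}

\begin{lem}\label{good}
The map $Y\to\hat Y=\lim_wY/F^wY$ is a weak equivalence.
\end{lem}

\begin{proof}
Fix the arity $n$ and first take $R=\Z$. For a field $k$, the homology of $\bigoplus_wB_w(n)\otimes k$ is $H_*(\mathfrak t_n\otimes k;k)$. By the Hochschild--Serre spectral sequences of the iterated semidirect product, it has dimension at most $n!$ and lies in weights $<n$. So $B_w(n)$ is acyclic for $w\ge n$, and the tower is homotopically constant from $Y/F^n$ on. Moreover $Y/F^n$ has finitely generated homology, and $\dim H^*(Y/F^n;k)\le n!$.

It follows that $H^*(Y/F^n;k)$ is the cohomology of the $k$-valued cochains on $\cP(n)$ which vanish on some $F^w$. These cochains are closed under the cup product. They include all $1$-cocycles, since a $1$-cocycle vanishes on $I^2$. So $H^*(Y/F^n;k)\to H^*(P_n;k)$ is onto, and it is bijective by dimension. As $k$ is arbitrary, $Y\to Y/F^n$ is a quasi-isomorphism. All the complexes $Y$ and $Y/F^w$ consist of free abelian groups, so these conclusions survive tensoring with $R$.
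\end{proof}

\subsection{Endomorphisms of the chain operad}

Let $\tau$ be the full twist, which generates the automorphism group of $\mu$. For a vertex $v$ of a tree $x$, let $\tau_v$ be the automorphism of $x$ obtained by placing $\tau$ at $v$ and identities at the other vertices. The $\tau_v$ commute. Their product is the full twist $z_x$, and $gz_x=z_yg$ for every braid $g:x\to y$.

For $u\in1+(a-1)R[[a-1]]$ put $u_x=\prod_vu(\tau_v)$. Then $\Ad_u(g)=u_y\,g\,u_x^{-1}$ defines an automorphism of the operad $\hat\cA$.

\begin{df}
A \emph{linear endomorphism} is an endomorphism $\phi$ of the operad of linear categories $\hat\cA$ which fixes the objects and preserves $\eps$ and the filtration. A \emph{twist} from $\phi$ to $\psi$ is a series $u$ with $\psi=\Ad_u\phi$.
\end{df}

A linear endomorphism acts on $\hat Y$. By Lemma \ref{good} it gives an element of $\pi_0\End(R)$, and this assignment respects composition.

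\begin{thm}\label{linear}
The space $\End(R)$ is equivalent to the nerve of the groupoid of linear endomorphisms and twists. On components the equivalence is the assignment just described.
\end{thm}

\begin{proof}
Let $\cG^w\subset\cA/I^{w+1}$ be the operad in groupoids formed by the elements with $\eps=1$. Put $X^w=N\cG^w$ and $\hat\cG=\lim\cG^w$. Let $Y^w\subset Y/F^{w+1}$ be the operad in Kan complexes defined by $\eps=1$. The formula $(g_1,\dots,g_s)\mapsto g_1\otimes\dots\otimes g_s$ defines a map $X^w\to Y^w$ of towers of fibrations.

By adjunction and Lemma \ref{good}, $\End(R)\simeq\Map(\cP,\lim Y^w)$. By \eqref{groupoid}, $\Map(\cP,\lim X^w)$ is the nerve of $\Hom(\PaB,\hat\cG)$. Every map $\PaB\to\hat\cG$ is isomorphic to one which fixes the objects. Such maps extend uniquely to linear endomorphisms, and the isomorphisms between them are the twists. It remains to show that
\[
\Map(\cP,X^w)\to\Map(\cP,Y^w)
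\]
is an equivalence for each $w$. For $w=0$ both operads are contractible. Let $w\ge1$ and argue by induction.

By \eqref{gr}, the kernel of $\eps\otimes1:\mathrm{gr}^wY\to B_w$ is a contractible operad ideal in $Y/F^{w+1}$. Dividing $Y^w$ by it gives a weakly equivalent operad $Y'$. The simplicial group $B_w$ acts freely on $Y'$ by addition, with quotient $Y^{w-1}$. The action is a map of operads. Indeed, elements of $Y'$ have augmentation one and $2w>w$, so
\[
(y+b)\circ_i(y'+b')=y\circ_iy'+q^*b+r^*b'.
\]
In the same way $B'=K(U_w,1)$ acts freely on $X^w$ with quotient $X^{w-1}$. The map $X^w\to Y'$ is equivariant for the injection
\[
B'\to B_w,\qquad(u_1,\dots,u_s)\mapsto\sum_i1\otimes\dots\otimes u_i\otimes\dots\otimes1.
\]
So the operad $Z=X^{w-1}\times_{Y^{w-1}}Y'$ is the induced principal bundle $(X^w\times B_w)/B'$. This gives a fibration sequence of operads
\[
X^w\to Z\to B_w/B'.
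\]

The normalized complex of $B_w/B'$ is $(\bar U^{\otimes j})_w$ in degree $j$ for $2\le j\le w$, and it is zero in the other degrees. Thus $B_w/B'$ is a finite iterated extension of operads $K(U_{w_1}\otimes\dots\otimes U_{w_j},j)$ with $j\ge2$ and all $w_i\ge1$. By Corollary \ref{tensor}, $\Map(\cP,B_w/B')$ is contractible. Hence $\Map(\cP,X^w)\simeq\Map(\cP,Z)$.

Finally, $Z$ is a homotopy pullback. The induction hypothesis therefore gives $\Map(\cP,Z)\simeq\Map(\cP,Y')\simeq\Map(\cP,Y^w)$.
\end{proof}

\section{The solutions of Deligne's conjecture over a ring}

\subsection{Group-like endomorphisms}

Let $\hat\cA^{\otimes r}$ have the objects of $\hat\cA$, with the completed $r$-th tensor powers of its modules of morphisms. The diagonal $\Delta:\hat\cA\to\hat\cA^{\otimes2}$ sends a braid $g$ to $g\otimes g$.

\begin{df}
A linear endomorphism $\phi$ is \emph{group-like} if $\Delta\phi(g)=\phi(g)\otimes\phi(g)$ for all braids $g$. The invertible group-like endomorphisms form the group $\GT(R)$. Those with $\phi(\tau)\equiv\tau\bmod I^2$ form the subgroup $\GT^1(R)$.
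\end{df}

This agrees with the familiar definitions. Write the series in $\Bin(R)$ as $a^\lambda$. Choose $e_1,e_2,\ldots\in P_n$ lifting a homogeneous basis of $\mathfrak t_n$. By the Poincar\'e--Birkhoff--Witt theorem, the ordered monomials in the $e_i-1$ form a topological basis of the completed group algebra. As a coalgebra it is thus the completed tensor product of the $R[[e_i-1]]$. Its group-like elements are the products $\prod e_i^{\lambda_i}$ with $\lambda_i\in\Bin(R)$.

For $R=\Q$, $\Z_p$ and $\Z$ the linear coefficient identifies $\Bin(R)$ with $R$. The group-like elements then form the Malcev, pro-$p$ and pronilpotent completions respectively. In each case $\GT(R)$ is the group of object-fixing automorphisms of that completion of $\PaB$. So it consists of Drinfeld's pairs $(\lambda,f)$, with $\lambda\in R^\times$ and $f$ in that completion of the free group of rank two \cite{Dr,F2}. The subgroup $\GT^1(R)$ is given by $\lambda=1$.

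\subsection{Automorphisms from symmetric cocycles}

A \emph{cocycle} will be a series $c\in R[[a-1,b-1]]$ with
\[
c(a,1)=1,\qquad c(a,b)=c(b,a),\qquad c(a,b)\,c(ab,d)=c(b,d)\,c(a,bd).
\]
The coboundaries are $\delta u=u(a)u(b)/u(ab)$ for $u\in1+(a-1)R[[a-1]]$. Thus $\Bin(R)=\ker\delta$ and $\Ex(R)=\mathrm{coker}\,\delta$.

For a list of commuting variables put
\[
c(a_1,\dots,a_m)=\prod_{i=2}^{m}c(a_1\cdots a_{i-1},a_i).
\]
This is the first coordinate of $(1,a_1)\cdots(1,a_m)$ for the commutative and associative product $(\xi,a)(\eta,b)=(\xi\eta\,c(a,b),ab)$. So it is symmetric. Multiplying in different orders gives, for lists $\mathbf a$ and $\mathbf b$,
\begin{align}
c(\mathbf a,\mathbf b)&=c(\mathbf a)\,c(\mathbf b)\,c(\textstyle\prod a_i,\prod b_i),\label{c1}\\
c(\mathbf a,\mathbf b)&=c(a_1b_1,\dots,a_mb_m)\textstyle\prod_ic(a_i,b_i),\label{c2}
\end{align}
where in \eqref{c2} both lists have length $m$.

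For a tree $x$ let $c_x$ be the value of $c$ on the list of all $\tau_v$. For $g:x\to y$ put
\[
\theta_c(g)=c_y\,g\,c_x^{-1}.
\]

\begin{lem}\label{theta}
The map $\theta_c$ is a linear endomorphism. Moreover $\theta_{cc'}=\theta_c\theta_{c'}$ and $\theta_{\delta u}=\Ad_u$.
\end{lem}

\begin{proof}
It is an equivariant functor which preserves $\eps$ and the filtration. By \eqref{c1},
\[
c_{x\circ_ix'}=(c_x\circ_ic_{x'})\cdot c(z_x\circ_i1,\,1\circ_iz_{x'}).
\]
Full twists are central, so the last factor commutes past every morphism $g\circ_ig'$. Hence $\theta_c$ respects $\circ_i$. The second claim holds because the $\tau_v$ commute. The third holds because $(\delta u)_x=u_x/u(z_x)$.
\end{proof}

\subsection{Separating the two parts}

A series $J(a_1,\dots,a_r)$ with constant term one defines an automorphism $\Ad_J$ of $\hat\cA^{\otimes r}$, as before. One substitutes for $a_i$ the element $\tau_v$ in the $i$-th tensor factor. Let $\mathrm{pr}_i:\hat\cA^{\otimes r}\to\hat\cA$ apply $\eps$ to all factors but the $i$-th. Call $J$ \emph{mixed} if every monomial of $J-1$ involves at least two of the variables $a_i-1$.

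\begin{lem}\label{unique}
Let $\phi,\psi:\PaB\to\hat\cA^{\otimes r}$ be operad maps which fix the objects and take values of augmentation one. If $\mathrm{pr}_i\phi=\mathrm{pr}_i\psi$ for all $i$, then $\psi=\Ad_J\phi$ for a unique mixed $J$.
\end{lem}

\begin{proof}
Let $M\subset(U^{\otimes r})_w$ be the sum of the terms with at least two factors of positive weight. By Corollary \ref{tensor} and \eqref{groupoid}, the groupoid $\Hom(\PaB,M)$ is contractible. Here $M$ is regarded as an operad in groupoids with one object.

Suppose that $\phi$ and $\psi$ agree in weights $<w$. Then $\psi(g)=\phi(g)(1+m(g))$ modulo higher weight, and $m$ is an operad map $\PaB\to M$. It is isomorphic to the zero map by an element $j\in M(2)$. Regard $j$ as a homogeneous polynomial in the $a_i-1$, so that $1+j$ is mixed. Then $\Ad_{1+j}\phi$ agrees with $\psi$ in weights $\le w$ and has the same projections. Iterating gives a convergent product $J$.

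If $\Ad_J\phi=\phi$ for a mixed $J\ne1$, the leading term of $J-1$ is a nontrivial automorphism of the zero map in one of these groupoids. This is impossible.
\end{proof}

\begin{prop}\label{factor}
Every linear endomorphism is uniquely of the form $\theta_c\phi_0$, with $c$ a cocycle and $\phi_0$ group-like.
\end{prop}

\begin{proof}
Write $\phi^{(r)}$ for the map $g\mapsto\phi(g)^{\otimes r}$ on braids. The maps $\Delta\phi$ and $\phi^{(2)}$ have the same projections. So $\Delta\phi=\Ad_J\phi^{(2)}$ for a unique mixed $J=J_\phi$. The endomorphism $\phi$ is group-like exactly when $J_\phi=1$.

Exchanging the tensor factors and using uniqueness shows that $J$ is symmetric. Applying $\Delta\otimes1$ and $1\otimes\Delta$ gives
\[
\Ad_{J(ab,d)J(a,b)}\,\phi^{(3)}=\Ad_{J(a,bd)J(b,d)}\,\phi^{(3)}.
\]
Both series are mixed, so uniqueness for $r=3$ shows that $J$ is a cocycle.

Now let $c$ be any cocycle. Formulas \eqref{c1} and \eqref{c2} for the lists $(\tau_v\otimes1)$ and $(1\otimes\tau_v)$ give
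\[
\Delta(c_x)=(c_x\otimes c_x)\cdot c(z_x\otimes1,1\otimes z_x)\cdot\prod_vc(\tau_v\otimes1,1\otimes\tau_v)^{-1}.
\]
The middle factor is central. All three factors commute with $(J_\phi)_x$. Hence $J_{\theta_c\phi}=c^{-1}J_\phi$. So $\theta_c^{-1}\phi$ is group-like for exactly one $c$, namely $c=J_\phi^{-1}$.
\end{proof}

\subsection{The classification}

Composition with Kaufmann's equivalence identifies $\Sol(R)$ with the components of $\End(R)$ which act trivially on $H_1(D_2(2);R)$. These components are invertible, because the homology operad is generated in arity two.

\begin{thm}\label{main}
For every commutative ring $R$,
\[
\pi_0\Aut(R)\cong\Ex(R)\rtimes\GT(R),\qquad\pi_1\Aut(R)\cong\Bin(R),\qquad\pi_i\Aut(R)=0\quad(i\ge2).
\]
An element of $\GT(R)$ with $\tau\mapsto\tau^\lambda$ acts on cocycles by $c\mapsto c(a^\lambda,b^\lambda)$. The set $\pi_0\Sol(R)$ is a torsor under $\Ex(R)\rtimes\GT^1(R)$, and each component of $\Sol(R)$ is a $K(\Bin(R),1)$.
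\end{thm}

\begin{proof}
By Lemma \ref{theta} and Proposition \ref{factor}, a series $u$ is a twist from $\theta_c\phi_0$ to $\theta_{c'}\phi_0'$ if and only if $\phi_0=\phi_0'$ and $c'=c\,\delta u$. By Theorem \ref{linear}, the components of $\End(R)$ are therefore the pairs $([c],\phi_0)$, and each is a $K(\ker\delta,1)$.

If $\phi_0(\tau)=\tau^\lambda$ then $\phi_0(\tau_v)=\tau_v^\lambda$ for all $v$. Hence $\phi_0\theta_c=\theta_{c(a^\lambda,b^\lambda)}\phi_0$. This gives the multiplication and shows that a pair is invertible exactly when $\phi_0$ is. Finally, $H_1(D_2(2);R)$ is the module $I/I^2$ of the object $\mu$, and $\theta_c$ fixes $\tau$. This gives the statement on solutions.
\end{proof}

\begin{cor}\label{integers}
Kaufmann's solution identifies $\pi_0\Sol(\Z)$ with $\widehat\Z\times\GT^1(\Z)$, and each component has the homotopy type of a circle. The map to $\pi_0\Sol(\Q)=\GT^1(\Q)$ has kernel $\widehat\Z$.
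\end{cor}

\begin{proof}
By the Appendix, $\Ex(\Z)\cong\widehat\Z$ and $\Ex(\Q)=0$. The product is direct because $\lambda=1$ on $\GT^1(\Z)$. The map $\GT(\Z)\to\GT(\Q)$ is injective because $\mathrm{gr}\,\cA$ is torsion-free over $\Z$.
\end{proof}

\section{Deligne's conjecture over ring spectra}

\subsection{Rigidity}

Let $\bar\K$ be the kernel of the augmentation $\K\to\Com$.

\begin{thm}\label{rigid}
For every prime $p$ the complex $\Der(\bar\K\otimes\F_p)$ is acyclic in all degrees.
\end{thm}

\begin{proof}
Take $R=\F_p$, and take all chains with these coefficients. Let $\cP_w$ be the nerve of the image of $\PaB$ in $\cG^w$. The automorphism groups of this image are finite $p$-groups.

In each arity and simplicial degree, $Y/F^{w+1}$ is a quotient of $\F_p[\cP_w]$. Conversely, $\F_p[\cP_w]$ is there a quotient of some $Y/F^{w'}$, because the augmentation ideal of the group algebra of a finite $p$-group is nilpotent. So Lemma \ref{good} gives $C_*(\cP)\simeq\mathrm{holim}_wC_*(\cP_w)$. Since $\cP_0$ is contractible, it suffices to prove that
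\[
\Der(C_*(\cP_w))\to\Der(C_*(\cP_{w-1}))
\]
is a quasi-isomorphism for $w\ge1$.

The kernels of the maps on automorphism groups are subgroups $M(n)\subset U_w(n)$. They are preserved by cabling and by deleting strands. So they form a $\Gamma$-module of finite vector spaces with $M(1)=0$. The operad $K(M,1)$ acts freely on $\cP_w$ with quotient $\cP_{w-1}$. Let $\cP'$ be the Borel construction of this action. It is an operad, equivalent to $\cP_{w-1}$, and there is a fibration sequence of operads
\[
\cP_w\to\cP'\to L,\qquad L=K(M,2).
\]

The cobar construction $[r]\mapsto\cP'\times L^r$ is a cosimplicial operad, coaugmented by $\cP_w$ and hence by $\cP$. The coaugmentation is zero on the factors $L$. Each $L(n)$ is simply connected, so Dwyer's theorem gives a quasi-isomorphism of $E$-bimodules
\[
C_*(\cP_w)\simeq\Tot C_*(\cP'\times L^\bullet).
\]
Up to a shift and an Eilenberg--Zilber equivalence, the $r$-th layer of the tower of partial totalizations is $C_*(\cP')\otimes\tilde C_*(L)^{\otimes r}$. On the last $r$ factors the action is given by the $\Gamma$-module structure. The layer $r=0$ is equivalent to $C_*(\cP_{w-1})$. We must show that $\Der$ vanishes on the layers with $r\ge1$.

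Such a layer is the homotopy limit of the bimodules $\tau_{\le s}C_*(\cP')\otimes\tilde C_*(L)^{\otimes r}$. Their successive fibres are shifts of $H_s(\cP_{w-1})\otimes\tilde C_*(L)^{\otimes r}$. The operad $E$ acts on $H_s(\cP_{w-1})$ through $H_0E=\Com$, and deleting strands extends this action to a $\Gamma$-module structure. Lemma \ref{modp} now applies with $V=H_s(\cP_{w-1})\otimes\tilde C_*(L)^{\otimes(r-1)}$.
\end{proof}

Call an abelian group $\Pi$ \emph{reduced cotorsion} if $\Hom(\Q,\Pi)=\mathrm{Ext}(\Q,\Pi)=0$. Groups of bounded exponent and finitely generated $\Z_p$-modules are examples.

\begin{cor}\label{cotorsion}
There is a complex $\Lambda$ of free abelian groups, whose homology groups are $\Q$-vector spaces, with $\Der(\bar\K\otimes\Pi)=\Hom(\Lambda,\Pi)$ for every abelian group $\Pi$. If $\Pi$ is reduced cotorsion, then $\Der(\bar\K\otimes\Pi)\simeq0$ and $\Der(\K\otimes\Pi)\simeq\Pi$.
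\end{cor}

\begin{proof}
Let $\Lambda$ be the direct sum over $n\ge2$ of the duals of the finitely generated free groups $\Hom_{\Sigma_n}(Q(n)[-1],\bar\K(n))$. The arity $n$ component of the differential of $\Der$ depends only on the components of arity $\le n$. So it is dual to a differential on $\Lambda$. By Theorem \ref{rigid}, $\Lambda/p$ is acyclic for every $p$. Thus every prime acts invertibly on $H_*\Lambda$.

The vanishing now follows from the universal coefficient theorem. For the last claim, $\Com\otimes\Pi$ is the constant $\Gamma$-module $\Pi$, so $\Der(\Com\otimes\Pi)\simeq\Pi$ by Proposition \ref{sphere}.
\end{proof}

\subsection{Lifting solutions}

Let $\mathcal M$ be the topological operad of McClure and Smith \cite{MS}. It acts on topological Hochschild cohomology, and they give an equivalence $D_2\simeq\mathcal M$.

\begin{df}
For a connective $E_\infty$-ring $R$, let $\Sol(R)$ be the space of maps $R[D_2]\to R[\mathcal M]$ over $\Com_R$ which agree with that equivalence on $H_1(D_2(2);\pi_0R)$.
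\end{df}

Again $\Sol(R)$ is identified with the components of $\Aut(R)$ which act trivially on $H_1(D_2(2);\pi_0R)$. So for an ordinary ring we recover the space studied above.

\begin{thm}\label{spectral}
Let $R$ be a connective $E_\infty$-ring such that $\pi_kR$ is reduced cotorsion for all $k>0$. Then extension of scalars gives equivalences $\Aut(R)\simeq\Aut(\pi_0R)$ and $\Sol(R)\simeq\Sol(\pi_0R)$. In particular
\[
\Sol(\Sp)\simeq\Sol(\Z)\simeq\widehat\Z\times\GT^1(\Z)\times S^1,
\]
where the first two factors are discrete.
\end{thm}

\begin{proof}
By adjunction, $\End(R)$ is the fibre of
\[
\Map(\Sp[D_2],R[D_2])\to\Map(\Sp[D_2],\Com_R)
\]
over the canonical map. Limits of operads are computed in each arity, and each $D_2(n)$ is equivalent to a finite complex. So $\End$ preserves the pullbacks and the Postnikov limit used below.

Put $R_k=\tau_{\le k}R$ and $\Pi=\pi_kR$. For $k\ge1$ the map $R_k\to R_{k-1}$ is a square-zero extension \cite[7.4.1.28]{HA}. Thus
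\begin{equation}\label{square}
R_k\simeq R_{k-1}\times_{R'}R_0,\qquad R'=R_0\oplus\Pi[k+1].
\end{equation}
The fibre of $\End(R')\to\End(R_0)$ over the identity has homotopy groups $H_{s-k-1}\Der(\bar\K\otimes\Pi)$. It is contractible by Corollary \ref{cotorsion}.

A map of connective modules over a connective ring is invertible if it becomes so after extension of scalars to $\pi_0$. So the homomorphism $\Aut(R')\to\Aut(R_0)$ has contractible fibre. It has a section, and hence both it and the section are equivalences. By \eqref{square}, $\Aut(R_k)\simeq\Aut(R_{k-1})$. Passing to the limit proves the claim for $\Aut$.

The condition defining $\Sol$ depends only on the image in $\Aut(\pi_0R)$. The groups $\pi_k\Sp$ are finite for $k>0$, so the last claim follows from Corollary \ref{integers}.
\end{proof}

The theorem applies also to $p$-completions of connective $E_\infty$-rings, such as $ku^\wedge_p$ and $MU^\wedge_p$, and to all connective $E_\infty$-algebras over $\Z/m$ with $m\ge1$.

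\subsection{Lifting the operad}

\begin{thm}\label{lift}
Let $\cO$ be an operad in spectra such that every $\cO(n)$ is bounded below. Then every equivalence $\Z[D_2]\simeq\K\to\Z\otimes\cO$ lifts to an equivalence $\Sp[D_2]\to\cO$.
\end{thm}

\begin{proof}
We lift the adjoint map $\Sp[D_2]\to\Z\otimes\cO$ along the tower $\tau_{\le k}\Sp\otimes\cO$, whose limit is $\cO$. By \eqref{square}, the obstruction at stage $k\ge1$ lies in $H_{-k-1}\Der(\K\otimes\pi_k\Sp)$. This group vanishes by Corollary \ref{cotorsion}. In each arity the resulting map is an integral homology isomorphism between bounded below spectra, so it is an equivalence.
\end{proof}

\section{Further developments and open questions}

\subsection{General ring spectra}
The hypothesis of Theorem \ref{spectral} cannot be dropped. Theorem \ref{main} for the dual numbers over $\Q$ gives $H_1\Der(\bar\K\otimes\Q)=\Q$. So $\pi_{k+1}\Sol(\Q\oplus\Q[k])\ne0$ for $k\ge1$.

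For a general connective $R$, Corollary \ref{cotorsion} reduces all obstruction groups to groups $\Hom$ and $\mathrm{Ext}$ from $H_*\Lambda$ to $\pi_kR$. By \cite[Theorem 1.3]{W}, $H_*\Lambda$ is expressed through the cohomology of Kontsevich's graph complex in all degrees. We do not compute it, and so we do not determine $\Sol(ku)$ or $\Sol(MU)$ before completion.

\subsection{Individual algebras and higher dimensions}
We have classified solutions as maps of operads. It remains to find out which individual Hochschild complexes distinguish the solutions in $\widehat\Z$. Our method does not extend to the little $n$-discs for $n\ge3$, since Theorems \ref{linear} and \ref{rigid} use that planar configuration spaces are aspherical.

\appendix
\section{Appendix: Symmetric cocycles over the integers}

\begin{prop}
We have $\Ex(R)=0$ for every $\Q$-algebra $R$. Moreover $\Ex(\Z_p)\cong\Z_p$ and $\Ex(\Z)\cong\prod_p\Ex(\Z_p)\cong\widehat\Z$.
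\end{prop}

\begin{proof}
Put $t=a-1$. Over a $\Q$-algebra, $\log c$ is a symmetric additive cocycle in $\xi=\log a$ and $\eta=\log b$. By Lazard's lemma \cite{La}, its part of degree $n$ is a multiple of $(\xi+\eta)^n-\xi^n-\eta^n$. So $c=\delta u$, and $u$ is unique if we require $u\equiv1\bmod t^2$. For $R=\Z$ or $\Z_p$, an integral $u$ can be normalized in this way by dividing by an integral series $a^\lambda$. For these two rings we obtain
\[
\Ex(R)=\{u\in1+t^2(R\otimes\Q)[[t]]:\delta u\text{ is integral}\}\big/\bigl(1+t^2R[[t]]\bigr).
\]

\emph{The local group.} We use Dwork's device. Let $\Psi$ raise each of the variables $a,b$ to the $p$-th power, and put
\[
\ell_p(v)=(1-\Psi/p)\log v=\tfrac1p\log(v^p/\Psi v)
\]
for series $v$ over $\Q_p$ which equal $1$ modulo terms of degree $\ge2$. This homomorphism commutes with $\delta$. It preserves integrality, since $v^p\equiv\Psi v\bmod p$ for integral $v$. It multiplies a leading term of degree $n\ge2$ by the unit $1-p^{n-1}$. So it is a bijection onto the series of order $\ge2$, both over $\Q_p$ and over $\Z_p$. Hence $\Ex(\Z_p)$ is the group of those $h\in t^2\Q_p[[t]]$ for which $h(ab)-h(a)-h(b)$ is integral, modulo $t^2\Z_p[[t]]$.

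Let $\mathrm{Int}\subset\Q[x]$ be the ring of integer-valued polynomials, and let $\mathfrak a$ be the ideal of those vanishing at $0$. Regard $h=\sum h_nt^n$ as the functional $\binom xn\mapsto h_n$ on $\mathfrak a$. The coefficients of $h(ab)-h(a)-h(b)$ are its values on the products $\binom xm\binom xn$ with $m,n\ge1$. So the condition says that $h$ induces a map $\mathfrak a/\mathfrak a^2\to\Q_p/\Z_p$.

Now $\mathfrak a/\mathfrak a^2=\mathrm{Tor}_1^{\mathrm{Int}}(\Z,\Z)$. For each prime $l$, Mahler's theorem identifies $\mathrm{Int}/l$ with the locally constant functions $\Z_l\to\F_l$. Evaluation at $0$ is a flat map out of this ring. Hence $(\Z\otimes^L_{\mathrm{Int}}\Z)\otimes^L\F_l\simeq\F_l$, and $l$ acts invertibly on $\mathfrak a/\mathfrak a^2$. It follows that $f\mapsto f'(0)$ is an isomorphism $\mathfrak a/\mathfrak a^2\cong\Q$. This functional corresponds to the series $\log a$.

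Since $\Hom(\Q,\Q_p/\Z_p)=\Q_p$, we get $h\equiv\alpha\log a\bmod\Z_p[[t]]$ for a unique $\alpha\in\Q_p$. The linear coefficient forces $\alpha\in\Z_p$. Conversely, each $\alpha\in\Z_p$ is realized by the cocycle $\delta u_{p,\alpha}$, where
\[
u_{p,\alpha}=\ell_p^{-1}\bigl(\alpha(\log a-t)\bigr).
\]
Thus $\Ex(\Z_p)\cong\Z_p$. The series $u_{p,\alpha}$ is integral in degrees $<p$, because $\log a$ is.

\emph{The global group.} The map $\Ex(\Z)\to\prod_p\Ex(\Z_p)$ is injective, since a rational series which is $p$-integral for all $p$ is integral. For surjectivity, let $(\alpha_p)$ be given. We choose the coefficients of $u\in1+t^2\Q[[t]]$ one at a time, so that $u/u_{p,\alpha_p}$ is $p$-integral for every $p$. In degree $n$ this prescribes the class of the new coefficient in $\Q_p/\Z_p$ for each $p$. The class is zero if $p>n$ and $p$ divides no denominator of an earlier coefficient. Since $\Q/\Z=\bigoplus_p\Q_p/\Z_p$, a rational number with these classes exists. Then $\delta u$ is an integral cocycle with image $(\alpha_p)$.
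\end{proof}

\end{document}
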